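\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{\it Remark}
\newcommand{\Dt}{\noindent{\it Proof}.- }
\newcommand{\cqd}{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\Sp}{\mathit{Sp}}
\newcommand{\Vol}{\mathit{Vol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}

\title{Special hypercomplex geometry in dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\noindent{\bf Abstract.} We classify the compact almost
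hyperhermitian eight-manifolds whose three complex volume forms are closed,
i.e., the compact hypercomplex manifolds with holonomy contained in
$\SL(2,\HH)$. Such a manifold admits a hyperk\"ahler metric, or it is finitely
covered by a nilmanifold or by a principal four-torus bundle over a
hyperk\"ahler four-orbifold. It follows that $\SL(2,\HH)$ is not the holonomy
group of any torsion-free connection on a compact eight-manifold.\par}

\section{Introduction}

In 1956, Obata \cite{Ob} showed that three complex structures $I$, $J$, $K$
which multiply like the imaginary quaternions are parallel for exactly one
torsion-free connection. The holonomy of such a hypercomplex manifold lies in
$\mathit{GL}(n,\HH)$, and the three groups
$$\Sp(n)\subset \SL(n,\HH)\subset \mathit{GL}(n,\HH)$$
all occur as local holonomy groups \cite{MS}. Compact hyperk\"ahler manifolds
realise the first one. Soldatenkov \cite{So} realised the last one, for $n=2$,
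on $\mathit{SU}(3)$ (see also \cite{BFGV}). Holonomy in the middle group is the
quaternionic counterpart of a trivial canonical bundle \cite{Ve}. To our
knowledge, it had not been decided whether $\SL(2,\HH)$ is itself the holonomy
group of a compact manifold.

The problem can be put in terms of differential forms. Mart\'{\i}n Cabrera
\cite{MC} attached three $\mathit{SU}(2n)$-structures, with complex volume forms
$\Psi_I$, $\Psi_J$, $\Psi_K$, to any almost hyperhermitian manifold. He used
them to recover Hitchin's lemma \cite{Hi}, which says that closed K\"ahler forms
$\omega_I$, $\omega_J$, $\omega_K$ are parallel. If we only ask for $\Psi_I$,
$\Psi_J$, $\Psi_K$ to be closed, we get precisely the manifolds with holonomy in
$\SL(n,\HH)$. We call them {\it special hypercomplex}. For $n=1$ the two
conditions agree, and the compact examples are tori and K3 surfaces, as in
Boyer's classification \cite{Bo}. For $n\geq2$ there are other compact examples:
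hypercomplex nilmanifolds \cite{BDV,DF}, and torus bundles given by Swann's
twist construction \cite{Sw}. The closest general result for $n=2$ is due to
Grantcharov, Lejmi and Verbitsky \cite{GLV}, who proved that there is an HKT
metric if and only if $h^{0,1}$ is even.

Here we prove that, in dimension eight, these examples exhaust the class
(Theorem \ref{main}): {\it a compact hypercomplex eight-manifold is special if
and only if it admits a hyperk\"ahler metric or it is finitely covered by a
hypercomplex nilmanifold or by a quaternionic torus bundle over a hyperk\"ahler
four-orbifold.} No symmetry, topological condition or special metric is assumed.
In particular, the holonomy $\SL(2,\HH)$ does not occur on compact
eight-manifolds, and a compact special hypercomplex eight-manifold with non-zero
Euler characteristic is hyperk\"ahler.

What singles out dimension eight is that the hyperhermitian forms at a point
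make up a Minkowski space. Section 2 gives the resulting integral formula of
Hodge index type, in the spirit of \cite{GLV}. In Section 3 we regard a metric
as a section of a bundle of hyperbolic five-spaces and try to make it harmonic.
Success gives a hyperk\"ahler metric, and failure gives a parallel foliation. A
similar dichotomy underlies Teleman's proof \cite{Te} of Bogomolov's theorem on
surfaces of class VII. In Section 4 we show that the foliation is transversely
hyperk\"ahler. The classification and its consequences are obtained in Section 5.

\section{Special hypercomplex manifolds}

Let $(g,I,J,K)$ be an almost hyperhermitian structure on a $4n$-manifold, with
K\"ahler forms $\omega_A=g(\cdot,A\cdot)$. We also write $I_0,I_1,I_2,I_3$ for
$1,I,J,K$. The form $\Psi_I$ of \cite{MC} is a constant multiple of
$(\omega_J+i\omega_K)^n$, and $\Psi_J$, $\Psi_K$ are defined cyclically. When
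$I$, $J$, $K$ are integrable, $\nabla$ denotes the Obata connection.

\begin{lemma}
The forms $\Psi_I$, $\Psi_J$, $\Psi_K$ are closed if and only if $I$, $J$, $K$
are integrable and the volume form of $g$ is $\nabla$-parallel.
\end{lemma}
\Dt An almost complex structure with a closed complex volume form is integrable.
In the integrable case $\nabla\Psi_I=\theta_0\otimes\Psi_I$, where $\theta_0$ is
real because quaternionic matrices have real determinant. Thus
$d\Psi_I=\theta_0^{0,1}\wedge\Psi_I$ vanishes exactly when
$\Psi_I\wedge\overline\Psi_I$ is parallel. \cqd

From now on $M$ is a compact connected hypercomplex eight-manifold with a
parallel volume form $\Vol$. Integrals are taken over $M$ with respect to $\Vol$.
Thus $\int\dv X=0$, where $\dv X=\tr\nabla X$. We say that $M$ is
{\it hyperk\"ahler} if some hyperhermitian metric is parallel.

On any hypercomplex manifold, $TM\otimes\mathbb C=E\otimes H$ with $H$ trivial
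of rank two. A two-form is called {\it invariant} if it is preserved by $I$, $J$
and $K$, i.e., if it lies in $S^2E^*\otimes\Lambda^2H^*$. The curvature $R$ of
$\nabla$ is invariant and belongs to $S^3E^*\otimes E$ \cite{Sa}. Hence
\begin{equation}\label{curv}
\mathit{Ric}(X,X)=0,\qquad \sum_{j=0}^3R(I_jX,Y)I_jX=0,
\end{equation}
and the first of these identities gives
\begin{equation}\label{boch}
\dv\bigl(\nabla_XX-(\dv X)X\bigr)=\tr\bigl((\nabla X)^2\bigr)-(\dv X)^2.
\end{equation}
We will repeatedly use that {\it a symmetric real bilinear map which is
$\HH$-linear in one argument is zero}. Indeed, such a map $S$ satisfies
$IJS(x,y)=S(Ix,Jy)=JIS(x,y)$.

Let $W$ be the bundle of symmetric bilinear forms preserved by $I$, $J$, $K$. It
has rank six and complexification $\Lambda^2E^*$. Since $\Lambda^4E^*$ has a
parallel trivialisation, the wedge product gives a parallel scalar product
$\la\cdot,\cdot\ra$ on $W$. We normalise it as follows: if a metric $g\in W$ has
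volume form $\Vol$, then $\la s,s\ra$ is the product of the two quaternionic
eigenvalues of $s$ with respect to $g$. Thus
$$\la g,g\ra=1,\qquad \la g,s\ra=\tfrac18\tr_gs.$$
The signature is $(1,5)$, and the forms $s\geq0$ make up the closed future cone.

For a bilinear form $S$, possibly vector-valued, $S^H$ is its component in $W$.
It is obtained by symmetrising and averaging over $I_0,\dots,I_3$. For a section
$s$ of a bundle with connection, we put $\Hess s=(\nabla\nabla s)^H$.

\begin{lemma}\label{index}
\begin{enumerate}
\item[{\rm (i)}] If $s$ is a section of $W$, the contraction of
$\Hess s\in W\otimes W$ by $\la\cdot,\cdot\ra$ has integral zero.
\item[{\rm (ii)}] Let $V$ be a real vector bundle with a connection of invariant
curvature. Let $\eta$ and $\eta'$ be one-forms with values in $V$ and $V^*$,
respectively. If $d\eta$ is invariant, then
$\int\la(\nabla\eta)^H,(\nabla\eta')^H\ra=0$.
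\end{enumerate}
\end{lemma}
\Dt The integrand in (i) is a divergence. For (ii), use indices $a,b,c$ for $E$
and $1,2$ for $H$. As $d\eta$ is invariant, $(\nabla\eta)^H$ is a constant
multiple of
$$\beta_{ab}=\nabla^1_{[a}\eta^2_{b]}=-\nabla^2_{[a}\eta^1_{b]}.$$
As the curvatures are invariant,
$[\nabla^1_a,\nabla^1_b]=[\nabla^2_a,\nabla^2_b]=0$. Therefore
$\nabla^1_{[a}\beta_{bc]}=\nabla^2_{[a}\beta_{bc]}=0$. Since the scalar product
is the wedge product, the integrand in (ii) is again a divergence. \cqd

A metric $G\in\Gamma(W)$ is called {\it Gauduchon} if $\int\la G,\Hess f\ra=0$
for all functions $f$. Given a metric $g$ with $\la g,g\ra=1$, put
$L=\tr_g\nabla\nabla$. By Gauduchon's theorem (see \cite{GLV}), there is a
function $\lambda>0$, unique up to scale, such that $\lambda g$ is Gauduchon.
The equation $Lf=f'$ is solvable if and only if $\int\lambda f'=0$. The second
half of the next proof is Lamari's duality argument \cite{La}.

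\begin{lemma}\label{lamari}
Let $\theta$ be a real one-form with $d\theta$ invariant, and let
$\beta=(\nabla\theta)^H$. If $\int\la G,\beta\ra\geq0$ for one Gauduchon metric
$G$, then this holds for all of them. In that case there is a function
$u\in L^1(M)$, bounded above, such that $\beta+\Hess u\geq0$ in the sense of
distributions.
\end{lemma}
\Dt Suppose that some Gauduchon metric gives a negative integral. By convexity,
there is one, $G$, with $\int\la G,\beta\ra=0$, and we can solve
$\la G,\beta+\Hess f\ra=0$. Since $G^\perp$ is negative definite, Lemma
\ref{index} with $\eta=\eta'=\theta+df$ gives $\beta+\Hess f=0$. Then all the
integrals vanish, a contradiction.

Let $\Hess^*:\Gamma(W)\to C^\infty(M)$ be the formal adjoint of $\Hess$. Its
kernel contains a metric, and $\int\la\cdot,\beta\ra$ is non-negative on the
non-negative elements of this kernel. By the Hahn--Banach theorem, this
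functional extends to a non-negative $W$-valued measure $\beta'$. The image of
$\Hess^*$ is closed, for it consists of the functions of integral zero. As
$\beta'-\beta$ annihilates the kernel, it equals $\Hess u$ for a distribution
$u$. Finally, $Lu$ is bounded below, so $u$ is an integrable function which is
bounded above. \cqd

\section{Harmonic metrics}

Fix a metric $g$ with $\la g,g\ra=1$, and let $L$ and $\lambda$ be as above. We
look for a metric $h\in\Gamma(W)$ with $\la h,h\ra=1$ and $Lh$ proportional to
$h$. Related existence theorems were proved by Corlette \cite{Co}, Jost and Yau
\cite{JY}, and Wu and Zhang \cite{WZ}. Our connection is not flat, our operator
is not in divergence form, and we will need a sign when existence fails. We
therefore give a direct proof, by the method of Uhlenbeck and Yau \cite{UY}.

On $g^\perp$ and $h^\perp$ we use the Euclidean product $-\la\cdot,\cdot\ra$,
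and one-forms are measured with $g$. The resulting products and norms are written
with a dot and $|\cdot|$. For $0<\varepsilon\leq1$, consider the equation
\begin{equation}\label{pert}
Lh+\varepsilon g=eh,\qquad\mbox{where}\quad
e=|\nabla h|^2+\varepsilon u,\quad u=\la h,g\ra\geq1.
\end{equation}
The value of $e$ is forced by $\la h,h\ra=1$.

Let $b=\nabla g$, and let $D$ be the connection obtained by projecting $\nabla$
to the summands of $W=\R g\oplus g^\perp$. Where $u>1$, write
$h=\cosh r\,g+\sinh r\,n$, with $r>0$ and $n\in g^\perp$ of unit length. Put
$t=b\cdot n$ and $b^\perp=b-t\otimes n$. Then $\nabla n=Dn+t\otimes g$ and
$$\nabla h=(dr+t)\otimes(\sinh r\,g+\cosh r\,n)+y,\qquad
y=\sinh r\,Dn+\cosh r\,b^\perp.$$
For a solution of (\ref{pert}), the Leibniz rule gives
\begin{equation}\label{Lu}
Lu=u\bigl(|dr+t|^2+|y|^2\bigr)+\varepsilon(u^2-1)
-2u\,(dr+t)\cdot t-2y\cdot b^\perp+\la h,Lg\ra.
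\end{equation}
Let $w=\log u$. Since $|dw|\leq|dr|$, we obtain
\begin{equation}\label{Lw}
Lw\geq\varepsilon(u-u^{-1})+\tfrac12|y|^2-|t|^2+\la h/u,Lg\ra-2|b|^2u^{-2}.
\end{equation}
The last three terms are bounded independently of $h$. Where $u=1$ the function
$w$ has a minimum, so $Lw\geq0$. Thus $Lw\geq-C$ on all of $M$.

\begin{lemma}\label{exist}
Equation (\ref{pert}) has a smooth solution for each $\varepsilon\in(0,1]$. A
family of solutions with $u$ uniformly bounded is bounded in $C^\infty$.
\end{lemma}
\Dt Assume a bound for $u$ and put $\zeta=\nabla h$. Up to a first order term,
$L$ is the connection Laplacian formed with the Levi-Civita connection of $g$,
which we use to differentiate the form index of $\zeta$. Commuting derivatives
in (\ref{pert}) gives
$$L\zeta=de\otimes h+e\zeta+O(1+|\zeta|).$$
The component of $\nabla_i\zeta_j$ along $h$ is $\zeta_i\cdot\zeta_j$, so
$-\la\nabla\zeta,\nabla\zeta\ra\geq-|\zeta|^4$. As $e\geq|\zeta|^2$, it follows
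that $L|\zeta|^2\geq-C(1+|\zeta|^2)$. We also have $Lu\geq\frac12|\zeta|^2-C$.
The maximum principle applied to $|\zeta|^2+2(C+1)u$ bounds $\zeta$. Elliptic
regularity then bounds all derivatives.

For existence, fix $\varepsilon$ and replace the connection of $W$ by
$D+s(\nabla-D)$, $0\leq s\leq1$. For $s=0$, $h=g$ is a solution. Inequality
(\ref{Lw}) at a maximum of $w$ bounds $u$ uniformly in $s$, so the set of $s$
with a solution is closed. At a solution, the linearised operator sends
$\psi\in\Gamma(h^\perp)$ to the $h^\perp$-component of $L\psi-e\psi$. It is
elliptic of index zero, and an element of its kernel satisfies
$$\tfrac12L|\psi|^2\geq e|\psi|^2-\sum_i(\psi\cdot\zeta_i)^2
\geq\varepsilon|\psi|^2.$$
Hence the operator is invertible, and the set of such $s$ is also open. \cqd

\begin{theorem}\label{dich}
If $M$ is not hyperk\"ahler, there are a nowhere zero section $\sigma\geq0$ of
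$W$ and a one-form $\theta$ such that
$$\la\sigma,\sigma\ra=0,\qquad\nabla\sigma=\theta\otimes\sigma,\qquad
\int\la G,(\nabla\theta)^H\ra\geq0$$
for every Gauduchon metric $G$.
\end{theorem}
\Dt Take solutions of (\ref{pert}) with $\varepsilon\to0$, and let $m=\max w$.

Suppose first that $m$ is bounded along a subsequence. By Lemma \ref{exist} there
is a limit $h$ with $Lh$ proportional to $h$, and we argue as Siu does for
harmonic maps from K\"ahler manifolds \cite{Si}. We have
$$\Hess h=\rho\otimes h+S,\qquad \rho=(\nabla h\cdot\nabla h)^H\geq0,\qquad
S\in g^\perp\otimes h^\perp.$$
Lemma \ref{index} (ii) with $\eta=\eta'=\nabla h$ gives
$\int(\la\rho,\rho\ra+\la S,S\ra)=0$. Now $\la\rho,\rho\ra\geq0$, and the tensor
product of two negative definite spaces is positive definite. Thus $S=0$. By
Lemma \ref{index} (i), $\int\la\rho,h\ra=0$. Hence $\rho=0$, $\nabla h=0$, and
$M$ is hyperk\"ahler.

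So we may assume $m\to\infty$. We have $\int\lambda Lw=\int\lambda L(w^2)=0$,
$w\geq0$ and $Lw\geq-C$. Using (\ref{Lw}) and the local maximum principle
\cite[Theorem 9.20]{GT}, we get
$$\int_{\{u>1\}}|y|^2\leq C,\qquad\int|dw|^2\leq Cm,\qquad
m\leq C\Bigl(1+\int w\Bigr).$$
Therefore a subsequence of $w/m$ converges in $W^{1,2}$ to a constant $c>0$. Put
$\chi=\max(w/m-c/2,0)$. On the support of $\chi$, $r\to\infty$ uniformly and
$$D(\chi n)=d\chi\otimes n+\chi\bigl(y/\sinh r-\coth r\,b^\perp\bigr).$$
So $\chi n$ is bounded in $W^{1,2}$. Along a further subsequence it converges
almost everywhere to $\frac c2n_\infty$, where $|n_\infty|=1$ and
$$Dn_\infty=-b+(b\cdot n_\infty)\otimes n_\infty$$
weakly. This equation makes $n_\infty$ Lipschitz, and then smooth. It says that
the null section $\sigma=g+n_\infty$ satisfies $\nabla\sigma=\theta\otimes\sigma$
with $\theta=b\cdot n_\infty$.

We may assume that $u\to\infty$, $h/u\to\sigma$ and $t\to\theta$ almost
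everywhere. Integrating (\ref{Lw}) against $\lambda$ and using dominated
convergence,
$$\int\lambda\bigl(\la\sigma,Lg\ra-|\theta|^2\bigr)\leq0.$$
Applying $L$ to $\la\sigma,g\ra=1$ shows that the bracket equals
$-\tr_g\nabla\theta$. This is the required inequality for $G=\lambda g$. The form
$d\theta$ is invariant, being the curvature of a parallel subbundle of $W$, so
Lemma \ref{lamari} completes the proof. \cqd

\section{The parallel foliation}

In this section $\sigma$ and $\theta$ are as in Theorem \ref{dich}, and
$\ell\subset W$ is the line bundle spanned by $\sigma$. We are free to replace
$(\sigma,\theta)$ by $(e^f\sigma,\theta+df)$. Our aim is to reach $\theta=0$.

The kernel $F$ of $\sigma$ is a parallel quaternionic line bundle, so it is
tangent to a foliation. Let $\pi:TM\to Q=TM/F$ be the projection. For $v\in F$,
the Bianchi identity shows that $\pi R(v,X)Y$ is symmetric in $X$ and $Y$, and
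hence zero. Therefore the local leaf spaces are hypercomplex four-manifolds, and
$\nabla$ induces their Obata connection. Tensors pulled back from them are called
{\it basic}. These are the sections of tensor bundles of $Q$ which are parallel
along the leaves.

We regard $\sigma$ as a metric on $Q$. Let $\nu$ be the hyperhermitian metric on
$F$ for which $\sigma\oplus\nu$ has volume form $\Vol$. Then
$\la\sigma,s\ra=\frac18\tr_\nu(s|_F)$ for $s\in W$. Wherever $\sigma$ is basic,
$\nu$ is a hyperk\"ahler metric on the leaves with Levi-Civita connection
$\nabla$. We write $\Delta_F=\tr_\nu\nabla\nabla$.

\subsection{A transverse metric}

The first half of the next proof follows an idea of Demailly \cite{De}.

\begin{proposition}
The section $\sigma$ can be chosen basic. In particular, the foliation is
Riemannian.
\end{proposition}
\Dt Let $u$ be given by Lemma \ref{lamari}. In a foliation chart write
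$e^u\sigma=f\sigma_0$, with $\sigma_0$ basic, and form $\Delta_F$ using
$\sigma_0$. Pairing $(\nabla\theta)^H+\Hess u\geq0$ with $\sigma_0$ gives
$\Delta_F\log f\geq0$. So $\log f$, and with it $f$, is subharmonic on almost
every plaque. The contraction of $\Hess(e^u\sigma)$ is $\frac18\Delta_Ff$. It is
thus a non-negative measure on $M$, and its mass is zero by Lemma \ref{index}
(i). A positive harmonic function with subharmonic logarithm is constant, so $f$
is constant on almost every plaque.

The volume form of $e^u\sigma$ therefore defines a measure $\mathfrak m$ on the
local leaf spaces which is preserved by the transition maps. Its density is
bounded and almost everywhere positive. Choose a smooth function $\chi$ with
$\chi'<0$ on $[0,1)$ and $\chi=0$ on $[1,\infty)$. Let $\bar x$ be the image of
$x\in M$ in a local leaf space. For a large constant $C$ and $s\in\ell_x$ with
$s\geq C\sigma$, put
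$$V(x,s)=\int\chi\bigl(|\exp_{\bar x}^{-1}z|_s^2\bigr)\,d\mathfrak m(z).$$
The transition maps are affine, so $V$ does not depend on the chart. It is smooth
and positive, has negative derivative in $s$, and tends to zero as $s\to\infty$.
Fix $0<V_0<\min_xV(x,C\sigma)$. The equation $V(x,s)=V_0$ defines a smooth
positive section $s$ of $\ell$. It is basic, because $V$ locally depends only on
$\bar x$ and $s$. \cqd

\subsection{An integral inequality}

From now on $\sigma$ is basic. Traces, dot products, norms and the K\"ahler forms
$\omega_A$ on $Q$ refer to $\sigma$. For a basic section $Z$ of $Q$, $\delta Z$
is the trace of $\nabla Z\in\mathrm{End}\,Q$.

We need the following theorem of \'Alvarez L\'opez and Kordyukov \cite{AK}.
Consider a Riemannian foliation of a closed manifold and a Euclidean bundle with
a flat metric connection along the leaves. Then every smooth section is the sum
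of a smooth leafwise parallel section, its {\it basic part}, and a
$C^\infty$-limit of sections of the form $\Delta_F\eta$. The two summands are
$L^2$-orthogonal. The basic part is the limit of the leafwise heat flow, so that
of a positive function is positive.

A {\it splitting} is an $\HH$-linear map $p:Q\to TM$ with $\pi p=1$. Then
$N=\nabla p$ is a one-form with values in $U=\mathrm{Hom}_\HH(Q,F)$. For
$y\in Q$, define
$$T_y\in\mathrm{End}_\R F,\qquad T_yv=N_vy,\qquad\kappa(y)=\tr T_y.$$
Note that $T_{Ay}=AT_y$ for $A=I,J,K$. If $Z$ is a local basic section of $Q$,
then $\nabla(pZ)$ restricts to $T_Z$ on $F$ and induces $\nabla Z$ on $Q$. In
particular $\dv(pZ)=\kappa(Z)+\delta Z$. Applying (\ref{boch}) to $pZ$ on $M$ and
to $Z$ on the local leaf space, and subtracting, we get
\begin{equation}\label{wal}
\dv\bigl(N_{pZ}Z-\kappa(Z)pZ\bigr)
=\tr(T_Z^2)-\kappa(Z)^2-\kappa(Z)\delta Z-\kappa(\nabla_ZZ).
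\end{equation}
This is an affine version of Walczak's formula \cite{Wa}.

Any $T\in\mathrm{End}_\R F$ can be written as $\sum_{j=0}^3I_j(c_j+B_j)$, where
$c_j\in\R$ and $B_j$ commutes with $I$, $J$, $K$ and has square $-|B_j|^2$. Then
$\tr(I_jT)=\pm4c_j$. Put $t_j=\tr((I_jT)^2)$ and $r_j=4(c_j^2-|B_j|^2)$.
Expanding the squares gives $t_j=2r_j-\sum_ir_i$, and so
\begin{align}
3t_0+t_1+t_2+t_3&=16\sum_{j=1}^3\bigl(|B_j|^2-c_j^2\bigr),\label{alg1}\\
t_0+t_1+t_2+t_3&=8\sum_{j=0}^3\bigl(|B_j|^2-c_j^2\bigr).\label{alg2}
\end{align}

\begin{lemma}\label{klemma}
There is a unique basic one-form $k$ such that
\begin{equation}\label{parts}
\int\bigl(\delta Y+k(Y)\bigr)=0
\end{equation}
for all basic sections $Y$ of $Q$. It is independent of $\sigma$, and it is the
uniform limit of the forms $\kappa$ of a sequence of splittings. Moreover,
\begin{equation}\label{quartic}
\int|k|^2\,(2\theta-k)\cdot k\leq0.
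\end{equation}
\end{lemma}
\Dt Let $k$ be the basic part of $\kappa$ for some splitting $p$. Then
(\ref{parts}) follows from $\int\dv(pY)=0$. This identity determines $k$ and does
not involve $\sigma$. Given $\eta\in\Gamma(Q^*)$, define $b\in\Gamma(U)$ by
$$by=\sum_{j=0}^3I_j^{-1}\,\mathrm{grad}_F\bigl(\eta(I_jy)\bigr)$$
for local basic $y$. The leaves are hyperk\"ahler, so the terms with $j>0$ are
divergence-free. Hence replacing $p$ by $p+b$ adds $\Delta_F\eta$ to $\kappa$.
This gives the required sequence.

Let $Z$ be globally defined and basic. Integrate (\ref{wal}), and use
(\ref{parts}) with $Y=k(Z)Z$. Along our sequence,
$$\int\tr(T_Z^2)\longrightarrow
\int\bigl(k(Z)^2+k(Z)\delta Z+k(\nabla_ZZ)\bigr)=-\int(\nabla_Zk)(Z).$$
Now let $Z$ be the $\sigma$-dual of $k$, and apply this to $Z$, $IZ$, $JZ$, $KZ$.
For $T=T_Z$ and $j>0$, we have $\pm4c_j=\kappa(I_jZ)\to k(I_jZ)=0$. Thus
(\ref{alg1}) gives
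$$\int\bigl(2(\nabla_Zk)(Z)+|k|^2\tr\nabla k\bigr)\leq0.$$
Since $\nabla\sigma^{-1}=-\theta\otimes\sigma^{-1}$, the integrand is
$\delta Y+2|k|^2\,\theta\cdot k$ for $Y=|k|^2Z$. Now (\ref{quartic}) follows from
(\ref{parts}). \cqd

\subsection{Leaf closures}

We recall Molino's structure theorem \cite{Mo}. A Riemannian foliation of a
closed manifold carries a locally constant sheaf $\CC$ of Lie algebras of local
basic sections of $Q$. Their flows preserve every global basic tensor, and their
orbits sweep out the leaf closures. On the transverse orthonormal frame bundle,
the closures of the lifted leaves are the fibres of a fibration over a compact
manifold $\Sigma$. The lifts of a local basis $\xi_1,\dots,\xi_r$ of $\CC$ frame
these fibres modulo the leaves, and they commute with all global basic fields.
If $r=0$, all leaves are compact with finite holonomy.

Carri\`ere \cite{Ca} proved that $\CC$ is nilpotent when the leaves have
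polynomial growth. This is so here, because they are complete and Ricci-flat.
The next lemma is a form of a result of \'Alvarez L\'opez \cite{Al}.

\begin{lemma}\label{alv}
The one-form $\gamma=2\theta-k$ annihilates $\CC$, and $\Lambda^r\CC$ has a basic
norm such that $d\log\|\xi_1\wedge\dots\wedge\xi_r\|=\gamma$.
\end{lemma}
\Dt The transverse Riemannian divergence is $\dv_\sigma Y=\delta Y+2\theta(Y)$.
So $\gamma$ is the only basic form with $\int\dv_\sigma Y=\int\gamma(Y)$ for all
basic $Y$.

On the frame bundle, let $m$ be the contraction of the transverse volume density
with $\xi_1\wedge\dots\wedge\xi_r$. As $\CC$ is unimodular, $m$ is locally a
density on $\Sigma$. Let $m'$ be the push-forward to $\Sigma$ of the product of
$\Vol$ and Haar measure. The ratio $m/m'$ is invariant under the structure group,
and we take it as $\|\xi_1\wedge\dots\wedge\xi_r\|$. Its differential annihilates
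$\CC$. The horizontal lift of $Y$ commutes with the $\xi_i$ and projects to a
field $Y'$ on $\Sigma$. Hence
$$\dv_\sigma Y=\dv_mY'=\dv_{m'}Y'+d\log(m/m')(Y).$$
Integration gives $d\log(m/m')=\gamma$. \cqd

We collect three local facts. A section $\xi$ of $\CC$ preserves $I$, $J$, $K$,
and hence $\nabla$. So $P=\nabla\xi$ is $\HH$-linear, and $\tr\nabla\nabla\xi=0$
by (\ref{curv}). Since $\xi$ preserves $\sigma$, we have $P+P^*=-\theta(\xi)$.

(a) At a zero of a non-zero section $\xi$, the map $P$ is non-zero, hence
invertible. So the zeros are transversely isolated and non-degenerate. If $\xi$
is central and $\xi(x)\neq0$, the evaluation $\CC\to Q_x$ is injective, for
$\xi'(x)=0$ implies $\nabla_{\xi(x)}\xi'=0$. In particular $r\leq4$.

(b) Where $\xi\neq0$, the logarithmic derivative of the section
$|\xi|^2\sigma^{-1}$ of $\ell^{-1}$ is $\eta=d\log|\xi|^2-\theta$. Writing
$P^*P=c^2$, we find $|\eta|^2=4c^2/|\xi|^2$ and
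$\tr\nabla\eta+|\eta|^2=8c^2/|\xi|^2$. Therefore
\begin{equation}\label{kato}
\tr\nabla\eta=|\eta|^2.
\end{equation}

(c) If $[\xi,\xi']=0$, the sections $\mu_A=\omega_A(\xi,\xi')\sigma^{-1}$ of
$\ell^{-1}$ satisfy
\begin{equation}\label{mu}
\nabla_X\mu_A=\omega_A\bigl(X,\theta(\xi')\xi-\theta(\xi)\xi'\bigr)\sigma^{-1}.
\end{equation}
This follows from $\omega_A(PX,\xi')=\omega_A(X,P^*\xi')$ and
$\nabla_{\xi'}\xi=\nabla_\xi\xi'$.

\begin{theorem}\label{transverse}
The section $\sigma$ can be chosen parallel, and $k=0$. Furthermore, either all
the leaves are compact or $\sigma$ is transversely flat.
\end{theorem}
\Dt It suffices, for the first assertion, to find a basic $\sigma$ with
$k=c\theta$ for a constant $0<c<2$. Indeed, (\ref{quartic}) then reads
$(2/c-1)\int|k|^4\leq0$.

Take $g=\sigma\oplus\nu$ for some splitting, and let $\lambda g$ be Gauduchon.
Divide $\sigma$ by the basic part of $\lambda$. For basic one-forms $\eta$, put
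$\deg\eta=\int\tr\nabla\eta$. By this normalisation and Theorem \ref{dich},
$$\deg df=0\quad\mbox{for all basic }f,\qquad\deg\theta\geq0.$$
By (\ref{parts}), $\deg\eta=\int(\gamma-\theta)\cdot\eta$. Hence
$$\deg\gamma=\deg\theta+\int|\gamma-\theta|^2.$$
Thus $\deg\gamma\leq0$ implies $\gamma=\theta$, i.e., $k=\theta$. We now go
through the values of $r$.

If $r=0$, then $\gamma$ is the differential of a basic function. If $r=4$, then
$\gamma=0$ by (a) and Lemma \ref{alv}. In both cases $\deg\gamma=0$.

If $r=1$, then $\psi=|\xi|^2/\|\xi\|^2$ is a global basic function, and
$\eta=2\gamma-\theta+d\log\psi$ satisfies (\ref{kato}). By (a), $\psi$ vanishes
on at most finitely many compact leaves, and $|\eta|$ is bounded by a multiple of
the inverse distance to them. As they have codimension four, they produce no
boundary terms, and
$$\int|\eta|^2=\int\tr\nabla\eta=\int(\gamma-\theta)\cdot\eta
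=\deg(2\gamma-\theta).$$
By the Cauchy--Schwarz inequality, this number is at most
$\int|\gamma-\theta|^2=\deg(\gamma-\theta)$. So $\deg\gamma\leq0$.

If $r=2$, then $\CC$ is abelian. For a basis $\xi,\xi'$ put
$\psi=|\xi\wedge\xi'|/\|\xi\wedge\xi'\|$. Where $\psi>0$, the logarithmic
derivative of $(\sum_A\mu_A^2)^{1/2}=|\xi\wedge\xi'|\sigma^{-1}$ is
$\eta=\gamma-\theta+d\log\psi$. The endomorphism $\sum_A\omega_A(\xi,\xi')A$
preserves the plane spanned by $\xi$ and $\xi'$. So, by (\ref{mu}), $\eta$ is
dual to a vector in this plane. It is therefore orthogonal to $\gamma$ and to the
differential of every global basic function. Hence
$$0=\deg d(\psi^2)=-2\int_{\{\psi>0\}}|d\psi|^2.$$
Thus $\psi$ is a positive constant, $\eta=\gamma-\theta$, and $\deg\gamma=0$.

If $r=3$, a generic orbit of $\CC$ in a local leaf space is locally a unimodular
three-dimensional group. The $\omega_A$ restrict to forms preserved by the group,
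so these restrictions are closed. They span the two-forms of the orbit, and
$d\omega_A=\theta\wedge\omega_A$. So $\theta$ annihilates $\CC$, and the $\mu_A$
in (\ref{mu}) are parallel.

When $\CC$ is abelian, the $\mu_A$ give a parallel isomorphism
$\Lambda^2\CC\cong\ell^{-1}\otimes\R^3$, whence
$(\Lambda^3\CC)^2\cong\ell^{-3}$. Otherwise $\CC$ is the Heisenberg algebra. Its
centre is $\mathfrak z\cong\Lambda^2(\CC/\mathfrak z)$, and the $\mu_A$ identify
$\mathfrak z\otimes\CC/\mathfrak z$ with $\ell^{-1}\otimes\R^2$. Then
$\mathfrak z^3\cong\ell^{-2}$ and $\Lambda^3\CC\cong\mathfrak z^2$.

Modulo differentials of basic functions, $\gamma$ is therefore $\frac32\theta$ or
$\frac43\theta$. After a further rescaling of $\sigma$, we have
$k=\frac12\theta$ or $k=\frac23\theta$. This proves the first assertion.

Now let $\sigma$ be parallel, so that $\gamma=0$, and suppose $r>0$. Sections of
$\CC$ satisfy $\tr\nabla d|\xi|^2=2|\nabla\xi|^2$. A hyperk\"ahler four-manifold
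with a non-zero parallel field is flat, so it is enough to find $\xi\neq0$ of
constant length. For $r=1$ or $3$, the isomorphisms above and $\gamma=0$ show
that a central section is globally defined up to sign. The maximum principle then
applies to $|\xi|^2$. For $r=4$, the length of a central section is preserved by
$\CC$, hence constant.

For $r=2$, the $\mu_A$ are constant. So $\xi'=\tau\xi$ with respect to a fixed
complex structure of the hyperk\"ahler sphere, where $\tau$ is holomorphic and
$|\xi|^2\,\mathrm{Im}\,\tau$ is a positive constant. A change of basis moves
$\tau$ by an isometry of the hyperbolic plane. Thus
$f=|d\tau|^2/(\mathrm{Im}\,\tau)^2$ is a global function. On a Ricci-flat
K\"ahler manifold $\log|d\tau|^2$ is subharmonic, while
$-\log\mathrm{Im}\,\tau$ is strictly subharmonic where $d\tau\neq0$. So $f$ has
no positive maximum, and $\tau$ and $|\xi|$ are constant. \cqd

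\section{The classification}

We first describe the models. Let a torus $T^4=\HH/\Lambda$ act effectively and
with finite stabilisers on a compact eight-manifold $P$, and let the orbifold
$B=P/T^4$ be hyperk\"ahler. Let $\alpha$ be an $\HH$-valued connection form with
\begin{equation}\label{model}
d\alpha=\varphi+\omega_I\otimes Iq+\omega_J\otimes Jq+\omega_K\otimes Kq,
\end{equation}
where $\varphi$ is an $\HH$-valued anti-self-dual form on $B$ and $q\in\HH$ is
constant. The connection identifies $TP$ with $TB\oplus\HH$, and so defines $I$,
$J$, $K$ on $P$. We call $P$ a {\it quaternionic torus bundle}. Over a smooth
base, this is Swann's twist \cite{Sw} of $B\times T^4$.

For quaternionic lines $Q$ and $F$, consider the alternation
$$Q^*\otimes\mathrm{Hom}_\HH(Q,F)\to\Lambda^2Q^*\otimes F,\qquad
N\mapsto\Phi,\quad\Phi(y,z)=N_yz-N_zy.$$
It is injective. If $e_i$ is an orthonormal basis of $Q$ and
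$q=\frac12\sum_iN_{e_i}e_i$, then $\sum_i\Phi(e_i,Ae_i)=4Aq$. So $-\Phi$ has the
shape (\ref{model}), and a count of dimensions shows that every such form arises.
On $P$, choose $N$ with $\Phi=-d\alpha$, and add it to the direct sum of the
Levi-Civita and trivial connections. The result is torsion-free and preserves
$I$, $J$, $K$ and the volume form. Hence $P$ is special hypercomplex.

\begin{lemma}\label{split}
In the situation of Theorem \ref{transverse}, there are a splitting and a
parallel section $b_0$ of $U$ such that $(\nabla N)^H=\sigma\otimes b_0$ and
$N_v=0$ for all $v\in F$.
\end{lemma}
\Dt As $\sigma$ and $\nu$ are parallel, $U$ has a parallel metric. Fix any metric
$g$ with $\la g,g\ra=1$. On $\Gamma(U)$ the operator $L$ has index zero, and its
kernel consists of the parallel sections. If $Lb=(\tr_g\sigma)b_0$ with $b_0$
parallel, the maximum principle for $b\cdot b_0$ gives $b_0=0$. So the sections
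$(\tr_g\sigma)b_0$ complement the image of $L$, and we can choose a splitting
with $\tr_g\nabla N=(\tr_g\sigma)b_0$.

Then $S=(\nabla N)^H-\sigma\otimes b_0$ lies in the negative definite bundle
$g^\perp\otimes U$. The form $dN$ is the curvature acting on $p$, so it is
invariant. Since $\sigma\otimes b_0$ is parallel and null, Lemma \ref{index} (ii)
gives $\int\la S,S\ra=0$. Hence $S=0$.

In particular, $N|_F$ is coclosed along the leaves. Its $L^2$-norm is therefore
minimal among all splittings. On the other hand, for an arbitrary splitting, sum
(\ref{wal}) over a local basic orthonormal frame $e_i$. The vector field on the
left is independent of the frame, which may be taken parallel at any given point.
Thus
$$\int\sum_i\tr(T_{e_i}^2)=\int|\kappa|^2.$$
Apply (\ref{alg2}) to $T=T_y$ with $|y|=1$, noting that
$|\kappa|^2=16\sum_jc_j^2$. We obtain $\int|N|_F|^2\leq C\int|\kappa|^2$, with
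$C$ universal. By Lemma \ref{klemma} and $k=0$, the right side can be made
arbitrarily small. So the minimum is zero. \cqd

\begin{theorem}\label{main}
A compact connected hypercomplex eight-manifold $M$ has Obata holonomy contained
in $\SL(2,\HH)$ if and only if one of the following holds:
\begin{enumerate}
\item[{\rm (i)}] $M$ admits a compatible hyperk\"ahler metric;
\item[{\rm (ii)}] a finite cover of $M$ is a quaternionic torus bundle over a
compact hyperk\"ahler four-orbifold;
\item[{\rm (iii)}] a finite cover of $M$ is a two-step nilmanifold with a
left-invariant hypercomplex structure.
\end{enumerate}
\end{theorem}
\Dt Hyperk\"ahler manifolds and quaternionic torus bundles are special, and so
are hypercomplex nilmanifolds \cite{BDV}. The property passes to finite
quotients, because the determinant of the holonomy is real and positive.

Conversely, let $M$ be special and not hyperk\"ahler. Theorems \ref{dich} and
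\ref{transverse} apply, and we take the splitting of Lemma \ref{split}. Then $N$
is a section of $Q^*\otimes U$. Let $\Phi$ and $q$ be as above. The $F$-valued
one-form $\alpha=1-p\pi$ has $d\alpha=-\Phi$. Note that $\Phi\not\equiv0$, for
otherwise $\sigma\oplus\nu$ would be parallel.

{\it The bundle $F$ is flat.} For $v,v'\in F$ and $y,z\in Q$, differentiating
$\nabla p=N$ gives $R(v,v')pz=0$ and $R(v,py)pz=(\nabla_vN)_yz$. By the Bianchi
identity, $R(v,py)v'$ is symmetric in $v$ and $v'$, hence zero, and
$$R(py,pz)v=-(\nabla_v\Phi)(y,z).$$
The left side is $\nu$-skew in $v$. So, for basic $y$ and $z$, $\Phi(y,z)$ is a
Killing field of the Ricci-flat leaves, and
$\Delta_F|\Phi|^2=2|\nabla\Phi|_F|^2$. By integration, $\Phi$ is parallel along
the leaves, and $R(py,pz)v=0$. Finally, $R(v,v')$ is $\HH$-linear and annihilates
the image of $\Phi$. So $F$ is flat on the open set where $\Phi\neq0$.
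Hypercomplex structures are real analytic, by the twistor construction \cite{Sa},
and therefore $F$ is flat everywhere.

{\it The form $\Phi$ is harmonic.} By flatness, $d\Phi=0$. The second identity in
(\ref{curv}) gives $\sum_i(\nabla_{e_i}N)_ze_i=\sum_i(\nabla_zN)_{e_i}e_i$.
Together with Lemma \ref{split}, this yields
$$\sum_i(\nabla_{e_i}\Phi)(e_i,z)=4b_0z-2\nabla_zq.$$
Taking one more transverse divergence, we get $\tr\nabla\nabla q=0$. By the
maximum principle for $|q|^2$, the section $q$ is parallel. So the self-dual part
of $\Phi$ is parallel and the anti-self-dual part is closed.

{\it Compact leaves.} Suppose that all leaves are compact. They are flat
hyperk\"ahler four-manifolds, hence tori, because a non-trivial element of
$\Sp(1)$ has no eigenvalue one. For the same reason, only finitely many leaves
have non-trivial transverse holonomy. Their complement is a torus bundle with the
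same fundamental group as $M$. Local parallel sections of $F$ commute with $pZ$
for basic $Z$, so the period lattices of the fibres are parallel. The monodromy
of $F$ thus preserves a lattice and a metric, and it is finite.

On the finite cover where this monodromy is trivial, the parallel sections of $F$
generate a locally free action of $\HH$ with constant generic stabiliser
$\Lambda$. The torus $\HH/\Lambda$ acts effectively, $\sigma$ is a hyperk\"ahler
metric on the quotient, and $\alpha$ is a connection satisfying (\ref{model}).
This is case (ii).

{\it Flat transverse metric.} By Theorem \ref{transverse}, the remaining
possibility is that $Q$ is flat. Then $\tr\nabla d|\Phi|^2=2|\nabla\Phi|^2$, so
$\Phi$ is parallel. On the universal cover, the components of $\pi$ and $\alpha$
in parallel orthonormal frames of $Q$ and $F$ form an orthonormal coframe of a
complete metric. Its structure equations, $d\pi=0$ and $d\alpha=-\Phi$, have
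constant coefficients. So the universal cover is a two-step nilpotent Lie group
$G$, on which $I$, $J$, $K$ are left-invariant.

Deck transformations change the coframe by constant orthogonal matrices. Hence
$\pi_1(M)$ is a discrete cocompact subgroup of the semidirect product of $G$ with
a compact group of automorphisms. By Auslander's theorem \cite{Au}, such a
subgroup meets $G$ in a lattice of finite index. This is case (iii). \cqd

\begin{corollary}
If the holonomy group of a torsion-free connection on a compact eight-manifold
is contained in $\SL(2,\HH)$, then it is conjugate to a subgroup of $\Sp(2)$ or
of $(\Sp(1)\times\Sp(1))\ltimes\HH$. In particular, it is neither $\SL(2,\HH)$
nor $\Sp(1,1)$.
\end{corollary}
\Dt If there is no parallel metric, the holonomy preserves $F$, $\sigma$ and
$\nu$, by Theorems \ref{dich} and \ref{transverse}. \cqd

The next result is a global counterpart of Hitchin's lemma for the complex volume
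forms.

\begin{corollary}
Let $M$ be a compact connected almost hyperhermitian eight-manifold with
$d\Psi_I=d\Psi_J=d\Psi_K=0$. If the Euler characteristic or some Pontryagin
number of $M$ is non-zero, then $I$, $J$, $K$ are the complex structures of a
hyperk\"ahler metric.
\end{corollary}
\Dt Otherwise $TM\cong F\oplus Q$, where $F$ has a flat metric connection and $Q$
has a metric connection with basic curvature. All characteristic forms of degree
eight then vanish. \cqd

\begin{corollary}
Let $M$ be a compact simply connected hypercomplex eight-manifold such that
$(M,I)$ has holomorphically trivial canonical bundle. Then $M$ is hyperk\"ahler
or it is a quaternionic torus bundle.
\end{corollary}
\Dt Write a holomorphic volume form as $e^{f_1+if_2}\Psi_I$, and let
$\nabla\Psi_I=\theta_0\otimes\Psi_I$. Holomorphicity means that
$\theta_0+df_1=\pm I\,df_2$. As $d\theta_0$ is invariant, $d(I\,df_2)$ is
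orthogonal to $\omega_I$, and $f_2$ is constant by the maximum principle. Thus
$e^{f_1}\Psi_I$ is parallel, and Theorem \ref{main} applies. \cqd

\begin{remark}{\rm
The parity criterion of \cite{GLV} takes a concrete form on our models. A metric
$G$ is HKT if and only if $\int\la G,(\nabla\eta)^H\ra=0$ for all one-forms
$\eta$. Since $(\nabla\alpha)^H=-\frac12\sigma\otimes q$, there is no HKT metric
when $q\neq0$. On the other hand, the inverse of $\sigma\oplus\nu$ has divergence
$2q$, so this metric is HKT when $q=0$.}
\end{remark}

\end{document}
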